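\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Large Genus Asymptotics on Hurwitz Spaces]
{Large Genus Asymptotics on Hurwitz Spaces and an Instanton Formula for Topological Recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every spectral curve with simple ramification, we express the large genus invariants of topological recursion as residues of a one-instanton kernel, with an explicit exponential bound on the error. We deduce complete asymptotic expansions of the correlators near ramification points, and of the free energies when the dominant instanton is a node. On Hurwitz spaces of arbitrary genus, this determines the growth of the higher genus potentials near the locus where the metric degenerates. For hyperelliptic curves, we bound the Borel radius from below by the length of the shortest saddle connection. Finally, we prove Zograf's conjecture that the constant in the asymptotics of Weil--Petersson volumes is $1/\sqrt\pi$.
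\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hurwitz space parametrizes pairs $(C,\lambda)$ consisting of a compact Riemann surface and a meromorphic function on it. Dubrovin \cite{Dub} attached a semisimple Frobenius structure on this space to each primary differential $\phi_0=d\Phi_0$. The function $\lambda$, written in the coordinate $s=\Phi_0$, is the $s$-derivative of a solution $F^o$ of the open WDVV equations \cite{Alm}. Ma \cite{Ma} recently extended both constructions to a larger class of differentials, and proposed to study their higher genus theory through topological recursion \cite{EO}.

Applied to $(C,\lambda,\Phi_0)$, the recursion produces free energies $F_g$ and correlators $\omega_{g,n}$. For Dubrovin's differentials these are, up to normalization, the higher genus potentials of the Frobenius manifold \cite{DOSS,DNOPS}. The recursion determines each genus separately, but the sum over $g$ diverges in general. To give it an analytic meaning, one must first know how its terms grow.

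Physics provides a precise prediction. Following Shenker \cite{She} and David \cite{Dav}, one expects $F_g$ to grow like $(2g)!\,A^{-2g}$, where the instanton action $A$ is an integral of $y\,dx$ on the spectral curve \cite{DMP}. The prefactor should come from tunneling of a single eigenvalue. Explicit formulas were obtained and tested numerically by Mari\~no, Schiappa and Weiss \cite{MSW} for matrix models, and in \cite{SSS,EGGLS} for Weil--Petersson volumes. These derivations are not proofs.

Rigorous asymptotics have been available for particular curves. They include the $\psi$-class intersection numbers \cite{Agg,GYZ}, their $\Theta$-class and $r$-spin analogues \cite{EGGGL}, and the Painlev\'e~I series \cite{Kap}. Mirzakhani and Zograf \cite{MZ} found the asymptotics of Weil--Petersson volumes up to a universal constant, which Zograf \cite{Zog} had conjectured to be $1/\sqrt\pi$. For a general curve, the best result known to us is the upper bound of order $(2g)!\,C^g$ due to Borot, Eynard and Giacchetto \cite{BEG}.

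In this paper we prove a one-instanton formula for all spectral curves with simple ramification. It requires no quantum curve, matrix integral or positivity. On a Hurwitz space the action that appears is
\[
A=(s-s')\lambda-F^o(s)+F^o(s'),
\]
where $s$ and $s'$ are two points with the same value of $\lambda$. In this sense the genus zero open extension governs the closed theory at large genus.

The proof starts from the Kontsevich--Witten tau-function, whose point in the Sato Grassmannian is generated by two Airy series. To study the coefficient of $\hbar^m$, we move this point by a loop group element that depends on $m$ and removes the leading divergence of both series. The tau-function then changes by a single vertex operator, which produces the instanton. We estimate the new tau-function through its Schur expansion, and the estimate survives the Gaussian convolution that leads to an arbitrary curve.

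\subsection{Main results}

A \emph{spectral curve} will consist of a Riemann surface $\Sigma$, points $P_1,\dots,P_N\in\Sigma$, holomorphic germs $x,y$ at these points, and a symmetric meromorphic bidifferential $B$. We assume that $dx$ has a simple zero and $dy\ne0$ at each $P_a$. The only pole of $B$ is a double pole on the diagonal, with biresidue one. Let $\sigma$ be the local involution preserving $x$, and define the \emph{action}
\[
A(z)=\int_{\sigma z}^{z}y\,dx .
\]
Starting from $\omega_{0,2}=B$, the recursion defines
\begin{multline}\label{TR}
\omega_{g,n+1}(z_0,z_I)=\sum_a\Res_{z=P_a}\frac{\int_{\sigma z}^zB(z_0,\cdot)}{2\,dA(z)}
\Big(\omega_{g-1,n+2}(z,\sigma z,z_I)\\
+\sum_{g'+g''=g,\ I'\sqcup I''=I}\omega_{g',|I'|+1}(z,z_{I'})\,\omega_{g'',|I''|+1}(\sigma z,z_{I''})\Big),
\end{multline}
where terms containing $\omega_{0,1}$ are omitted. For $g\ge2$ we put
\[
F_g=\omega_{g,0}=\frac1{4-4g}\sum_a\Res_{P_a}A\,\omega_{g,1}.
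\]
When $2g-2+n>0$, the form $\omega_{g,n}$ has poles only at the $P_a$, and its residues vanish.

Near $P_a$ choose a coordinate $\zeta=\zeta_a$ with $A=\frac23\zeta^3$; then $\sigma^*\zeta=-\zeta$. We call $R>0$ \emph{admissible} if the maps $\zeta_a^{-1}$ extend to biholomorphisms from the disc $\{\frac23|\zeta|^3<R\}$ onto pairwise disjoint open sets $D_a(R)\subset\Sigma$. We write $D(R)$ for their union. Every sufficiently small $R$ is admissible.

For $z$ near $P_a$, let $\gamma$ be a path from $z$ to $\sigma z$ in a punctured neighborhood of $P_a$. The \emph{instanton kernel} is the series of one-forms
\begin{equation}\label{K}
K(z)=\sum_{k\ge0}\hbar^kK_k(z)=K_0(z)\exp\Big(\sum_{n\ge1,\ 2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\int_\gamma\!\cdots\!\int_\gamma\omega_{g,n}\Big),
\end{equation}
where
\begin{equation}\label{K0}
K_0=\frac{d\zeta}{2\zeta}\exp\bigg(\frac12\int_\gamma\int_\gamma\Big(B-\frac{d\zeta'd\zeta''}{(\zeta'-\zeta'')^2}\Big)\bigg).
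\end{equation}
The form $K_0$ is unchanged if $\zeta$ is replaced by any other coordinate that is odd under $\sigma$. Given further points $z_1,\dots,z_n$, set
\begin{gather*}
\Lambda_J=\sum_{g\ge0,\ l\ge1}\frac{\hbar^{2g-2+l+|J|}}{l!}\underbrace{\int_\gamma\!\cdots\!\int_\gamma}_{l}\omega_{g,l+|J|}(\cdot,z_J),\\
K^{(n)}=\sum_{k\ge0}\hbar^kK^{(n)}_k=K\sum_{\Pi}\prod_{J\in\Pi}\Lambda_J,
\end{gather*}
where $\Pi$ runs over the set partitions of $\{1,\dots,n\}$. In particular, $K^{(0)}=K$.

In the following statements $n$ is fixed, $m=2g-2+n$, and $g\to\infty$. Differentials are estimated in fixed local coordinates.

\begin{thm}\label{main}
Let $R$ be admissible and let $0<R'<2R$. Then
\begin{equation}\label{formula}
\omega_{g,n}(z_1,\dots,z_n)=\frac1{2\pi}\sum_{a=1}^N\Res_{z=P_a}\sum_{0\le k<m/2}\frac{\Gamma(m-k)}{A(z)^{m-k}}\,K^{(n)}_k(z)+O\Big(\frac{m!}{R'^{\,m}}\Big),
\end{equation}
uniformly for $z_1,\dots,z_n$ in compact subsets of $\Sigma\setminus D(R)$.
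\end{thm}

The factor $2$ in the condition $R'<2R$ is the essential point. The error stays negligible when the contour of the residue is pushed to the boundary of $D(R)$, and even beyond. The next three theorems describe what the contour meets there.

Suppose that each $P_a$ lies inside a closed disc $U_a$ with smooth boundary, and that these discs are pairwise disjoint. Suppose also that $U_a$ is invariant under $\sigma$, which acts as $w\mapsto-w$ for a coordinate $w$ on a neighborhood of $U_a$, and that $A$ is holomorphic on this neighborhood and vanishes only at $P_a$. Let $\rho$ be the minimum of $|A|$ on $\bigcup_a\partial U_a$, and let $\mathcal N$ be the set where it is attained. We call the curve \emph{nodal} if the discs can be chosen so that each point of $\mathcal N$ is a zero of $dA$ and a nondegenerate minimum of $|A|$ along the boundary. The name reflects the equality $y(z_*)=y(\sigma z_*)$ at $z_*\in\mathcal N$. Let $v_*$ be the outward tangent vector at $z_*$ with $d^2A(v_*,v_*)=-A(z_*)$.

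\begin{thm}\label{nodal}
Let the curve be nodal, and let $z_1,\dots,z_n\notin\bigcup_aU_a$. There are coefficients $c_j(z_*)$ such that, for every $M$,
\[
\omega_{g,n}(z_1,\dots,z_n)=\frac{\Gamma(m)}{\sqrt m}\bigg(\sum_{z_*\in\mathcal N}\frac1{A(z_*)^m}\sum_{j<M}\frac{c_j(z_*)}{m^j}+O\Big(\frac1{\rho^mm^M}\Big)\bigg).
\]
They are obtained by applying Laplace's method to \eqref{formula}, and
\[
c_0(z_*)=\frac{K_0(v_*)}{(2\pi)^{3/2}}\prod_{i=1}^n\int_{z_*}^{\sigma z_*}B(\cdot,z_i).
\]
\end{thm}

\begin{thm}\label{open}
For any spectral curve, any admissible $R$ and any $M$,
\[
\omega_{g,1}(z)=-\frac1\pi\sum_{k<M}\frac{\Gamma(2g-1-k)}{A(z)^{2g-1-k}}\,K_k(z)+O\Big(\frac{\Gamma(2g-1-M)}{|A(z)|^{2g-1}}\Big),
\]
locally uniformly on $D(R)\setminus\{P_1,\dots,P_N\}$.
\end{thm}

\begin{thm}\label{hyper}
Consider the curve $y^2=Q(x)$ with its normalized Bergman bidifferential, where $Q$ is a polynomial of degree at least two with simple roots $P_a$. Let $L$ be the length, in the flat metric $|2y\,dx|$, of the shortest geodesic segment joining two of the $P_a$, possibly equal. Then
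\[
\limsup_{g\to\infty}\Big(\frac{|F_g|}{(2g)!}\Big)^{1/2g}\le\frac1L .
\]
\end{thm}

The number $L$ is the modulus of a period of $y\,dx$, as predicted in \cite{DMP}. Equality holds for the Gaussian curve, whose free energies are given by Bernoulli numbers.

We now return to Hurwitz spaces. Let $\phi_0=d\Phi_0$ be one of the differentials of \cite{Dub,Ma}. Take $x=\lambda$ and $y=\Phi_0$, and let $B$ be the Bergman bidifferential or one of its deformations \cite{Shr}. Near a simple critical point $P_a$, write $\lambda=u_a+w^2/2$ and $\Phi_0=\sum_ky_kw^k$. The Frobenius metric degenerates where $y_1=0$.

\begin{cor}\label{hurwitz}
Let $u^0$ be a point of a Hurwitz space at which all critical points of $\lambda$ are simple. Suppose that $\phi_0$ vanishes at exactly one of them, and that $y_3\ne0$ there. Then, for all $u$ near $u^0$ with $y_1\ne0$,
\[
F_g(u)=\frac{\Gamma(2g-\frac52)}{A_*^{2g-2}}\Big(c(u)+O(g^{-1})\Big).
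\]
Here $\pm A_*$ are the values of $A$ at the two zeros $w=\pm w_*\ne0$ of $dA$ near that critical point. As $u\to u^0$,
\[
A_*^2\sim-\frac{16}{225}\frac{y_1^5}{y_3^3},\qquad c(u)\to\frac1{2\pi\sqrt{30\pi}} .
\]
\end{cor}

The limiting constant is independent of the Hurwitz space and of $\phi_0$. It agrees with the constant for the Painlev\'e~I free energy, which follows from \cite{Kap}.

Finally, let $V_{g,n}$ be the Weil--Petersson volume of $\mathcal M_{g,n}$, and let $V_{g,1}(b)$ be the volume with one geodesic boundary of length $b$.

\begin{cor}\label{WP}
For every fixed $n\ge0$,
\begin{equation}\label{zograf}
V_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt{\pi g}}\Big(1+O(g^{-1})\Big).
\end{equation}
Moreover, let $A(z)=(\sin2\pi z-2\pi z\cos2\pi z)/4\pi^3$, fix $\ell>0$, and define $z_0\in(0,\frac12)$ by $(\log A)'(z_0)=\ell$. Then, with $m=2g-1$ and $b=\ell m$,
\begin{equation}\label{long}
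V_{g,1}(b)=\frac{\Gamma(m)\,e^{bz_0}A(z_0)^{-m}}{2\pi z_0b\,\sqrt{-2\pi m(\log A)''(z_0)}}\Big(1+O(g^{-1})\Big).
\end{equation}
\end{cor}

Formula \eqref{zograf} is the asymptotic formula conjectured by Zograf \cite{Zog}; our contribution is the value of the constant. Formula \eqref{long} confirms the prediction of Saad, Shenker and Stanford \cite{SSS} for lengths proportional to the genus. We are not aware of earlier proofs of either statement.

We do not prove Borel summability. When the dominant action is a period, as in Theorem~\ref{hyper}, we obtain only the upper bound.

\subsection{Organization of the paper}

Section~\ref{sec2} expresses the correlators and the instanton kernel through the Kontsevich--Witten tau-function. Section~\ref{sec3} constructs the modified tau-function. In Section~\ref{sec4} we estimate it and prove Theorem~\ref{main}. Theorems~\ref{nodal}--\ref{hyper} are proved in Section~\ref{sec5}, and the two corollaries in Section~\ref{sec6}.

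\section{Topological recursion in Airy coordinates}\label{sec2}

In this section we recall the Gaussian convolution formula for the correlators and identify $K$ with the insertion of a vertex operator.

\subsection{The Gaussian convolution}

We normalize the Kontsevich--Witten tau-function by
\[
\log\tau(t_1,t_3,\dots)=\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\sum_{d_1,\dots,d_n}\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\prod_{i=1}^n(2d_i+1)!!\,t_{2d_i+1}.
\]
Thus $\tau=1+\hbar(t_1^3/6+t_3/8)+\cdots$. If $t_k$ has weight $k$, the coefficient of $\hbar^p$ is a polynomial of weight $3p$.

Near $(P_a,P_b)$, write
\[
B=\delta_{ab}\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}+\sum_{k,l\ge1}\varphi^{ab}_{kl}\,d(\zeta^k)\,d(\zeta'^{\,l}).
\]
For odd $k$, introduce the one-forms
\begin{equation}\label{xi}
\xi_{a,k}(z)=-\frac1k\Res_{z'=P_a}\zeta_a(z')^{-k}B(z,z').
\end{equation}
Their expansion at $P_b$ is $\delta_{ab}\,d(\zeta^{-k}/k)-\sum_l\varphi^{ab}_{kl}\,d(\zeta^l)$. Take variables $t=(t_{a,k})$ with $k$ odd, write $t_a$ for the $a$-th group, and set
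\begin{gather*}
\cL=\frac12\sum_{a,b}\sum_{k,l\ \mathrm{odd}}\varphi^{ab}_{kl}\frac{\partial^2}{\partial t_{a,k}\partial t_{b,l}},\qquad
\cD_z=\sum_{a,k}\xi_{a,k}(z)\frac{\partial}{\partial t_{a,k}},\\
Z(t)=e^{\cL}\prod_a\tau(t_a),\qquad F(t)=\log Z(t)=\sum_{p\ge1}\hbar^pF^{[p]}(t).
\end{gather*}

\begin{prop}[\cite{Eyn,DOSS}]\label{graph}
The part of $F^{[m]}$ of degree $n$ in $t$ vanishes unless $m=2g-2+n$ for some $g\ge0$. In that case,
\[
\omega_{g,n}(z_1,\dots,z_n)=\cD_{z_1}\cdots\cD_{z_n}F^{[m]}\big|_{t=0}.
\]
\end{prop}

\begin{proof}
The recursion \eqref{TR} depends only on $\sigma$, $A$ and $B$. We may therefore assume that $x=\zeta^2/2$ and $y=\zeta$ near each $P_a$. For $n\ge1$, the statement is then the graph expansion of \cite{Eyn,DOSS}, written by means of Wick's theorem. No dilaton leaves occur because $y=\zeta$. In our sign convention,
$\omega_{1,1}=\sum_a(\frac18\xi_{a,3}+\frac12\varphi^{aa}_{11}\xi_{a,1})$.

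For $n=0$, use the dilaton equation $\frac13\partial_{t_3}\tau=\hbar(\hbar\partial_\hbar+\frac1{24})\tau$. Its operators commute with $\cL$, so $\frac13\sum_a\partial F^{[m+1]}/\partial t_{a,3}=mF^{[m]}$. Since $\Res_{P_b}A\,\xi_{a,k}=-\frac23\delta_{ab}\delta_{k3}$, this gives $F_g=F^{[2g-2]}(0)$.
\end{proof}

\subsection{The vertex operator}

Write $[\zeta^{-1}]=(\zeta^{-k}/k)_k$, and consider the KdV vertex operator
\[
\cX(\zeta)G(t)=\exp\Big(2\sum_{k\ \mathrm{odd}}t_k\zeta^k\Big)\,G\big(t-2[\zeta^{-1}]\big).
\]
We denote its action on the variables $t_a$ by $\cX_a(\zeta)$. For $z$ near $P_a$ with coordinate $\zeta$, define
\[
T_{b,l}(z)=\int_\gamma\xi_{b,l}=-2\delta_{ab}\frac{\zeta^{-l}}l+2\sum_{k\ \mathrm{odd}}\varphi^{ab}_{kl}\zeta^k
\]
and
\begin{equation}\label{Kt}
\mathbf K(z;t)=K_0(z)\exp\Big(2\sum_{k\ \mathrm{odd}}t_{a,k}\zeta^k+F\big(t+T(z)\big)-F(t)\Big).
\end{equation}

\begin{lem}\label{vertex}
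As Laurent series in $\zeta$ at each order in $\hbar$,
\[
\frac{d\zeta}{2\zeta}\,e^{\cL}\cX_a(\zeta)\prod_b\tau(t_b)=\mathbf K(z;t)Z(t),\qquad
\cD_{z_1}\cdots\cD_{z_n}\mathbf K(z;t)\big|_{t=0}=K^{(n)}(z).
\]
\end{lem}

\begin{proof}
For a linear function $\ell(t)$, we have
\[
e^{\cL}\big(e^{\ell}G\big)(t)=e^{\ell(t)+\frac12\varphi(\ell,\ell)}\,(e^{\cL}G)(t+\varphi\ell).
\]
Take $\ell=2\sum_kt_{a,k}\zeta^k$. The shift by $\varphi\ell$ and the shift in $\cX_a$ add up to $T(z)$. The quantity $\frac12\varphi(\ell,\ell)=2\sum_{k,l\ \mathrm{odd}}\varphi^{aa}_{kl}\zeta^{k+l}$ is the exponent in \eqref{K0}. This proves the first identity.

By \eqref{xi}, $\cD_{z_i}\ell=\int_\gamma B(\cdot,z_i)$. Proposition~\ref{graph} now shows that applying $\prod_{i\in J}\cD_{z_i}$ to the exponent in \eqref{Kt} gives $\Lambda_J$ at $t=0$. The second identity follows.
\end{proof}

\section{A modified Kontsevich--Witten tau-function}\label{sec3}

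In this section we remove the leading divergence from $\tau$. Fix integers $h,m\ge1$ with $m\le2h+1$, and work modulo $\hbar^{m+1}$. A product of two terms of order $\hbar^{h+1}$ then vanishes. Define $\mu_0=1$ and
\[
\mu_p=\max\Big\{\prod_iq_i!\ :\ \sum_iq_i=p,\ 1\le q_i\le h\Big\}.
\]
These weights satisfy
\begin{equation}\label{mu}
\mu_p\mu_q\le\mu_{p+q},\qquad \mu_p\le p!\ \text{ with equality for }p\le h,\qquad \mu_{2h}=\mu_{2h+1}=(h!)^2 .
\end{equation}
The last identity holds because moving a unit from a smaller part to a larger one increases the product.

\subsection{The Airy series}

Put
\[
u_p=\frac{\Gamma(p+\frac16)\Gamma(p+\frac56)}{2\pi\,2^p\,p!},\qquad v_p=-\frac{6p+1}{6p-1}\,u_p .
\]
Then $u_0=v_0=1$ and $|u_p|,|v_p|\le2^{-p}p!$. Define
\[
f_0=\sum_{p\ge0}u_p\Big(-\frac{3\hbar}{\zeta^3}\Big)^p,\qquad f_1=\zeta\sum_{p\ge0}v_p\Big(-\frac{3\hbar}{\zeta^3}\Big)^p,\qquad f_{j+2}=\zeta^2f_j .
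\]
The Wronskian identity for the Airy equation reads
\begin{equation}\label{wronski}
f_1(\zeta)f_0(-\zeta)-f_0(\zeta)f_1(-\zeta)=2\zeta .
\end{equation}
We use Kontsevich's theorem in its determinantal form \cite{Kon,KS}: for every $M$,
\begin{equation}\label{miwa}
\tau\Big(-\sum_{i=1}^M[\zeta_i^{-1}]\Big)=\frac{\det\big(f_{j-1}(\zeta_i)\big)_{i,j=1}^M}{\det\big(\zeta_i^{j-1}\big)_{i,j=1}^M}.
\end{equation}

We modify this basis by setting
\[
S(\zeta)=\frac1{2\pi}\sum_{h<p\le m}\Gamma(p)\Big(-\frac{3\hbar}{2\zeta^3}\Big)^p,\qquad
\tilde f_j(\zeta)=f_j(\zeta)-S(\zeta)f_j(-\zeta).
\]
For $h=m$ nothing is changed. In general $\tilde f_{j+2}=\zeta^2\tilde f_j$, and \eqref{wronski} remains valid because $S(\zeta)S(-\zeta)=0$. Define $\tilde u_p,\tilde v_p$ by expanding $\tilde f_0,\tilde f_1$ as above.

\begin{lem}\label{airy}
For $p\le m$, one has $|\tilde u_p|,|\tilde v_p|\le2^{-p}\mu_p$.
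\end{lem}

\begin{proof}
The coefficients with $p\le h$ are unchanged. Let $p=h+q$ with $1\le q\le h+1$. Then
\[
\tilde u_p=u_p-\frac1{2\pi}\sum_{k<q}(-1)^ku_k\frac{\Gamma(p-k)}{2^{p-k}},\qquad
\tilde v_p=v_p+\frac1{2\pi}\sum_{k<q}(-1)^kv_k\frac{\Gamma(p-k)}{2^{p-k}} .
\]
Let $E_\nu(x)=\sqrt{2x/\pi}\,e^x\mathsf K_\nu(x)$, where $\mathsf K_\nu$ is the modified Bessel function. The classical Mellin transform of $e^{-x}\mathsf K_\nu(x)$ gives
\[
\int_0^\infty x^{p-1}e^{-2x}E_\nu(x)\,dx=\frac{\Gamma(p+\frac12+\nu)\Gamma(p+\frac12-\nu)}{2^p\,p!}.
\]
The right-hand side equals $2\pi u_p$ for $\nu=\frac13$ and $-2\pi v_p$ for $\nu=\frac23$.

The asymptotic expansions of $E_{1/3}$ and $E_{2/3}$ are $\sum(-1)^ku_kx^{-k}$ and $\sum(-1)^kv_kx^{-k}$. For $x>0$, the remainder after $q\ge1$ terms is bounded by the modulus of the first omitted term \cite[\S10.40(ii)]{DLMF}. Up to sign, $2\pi\tilde u_p$ and $2\pi\tilde v_p$ are the integrals of these remainders against $x^{p-1}e^{-2x}$. Hence
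\[
|\tilde u_p|,|\tilde v_p|\le\frac1{2\pi}\,\frac{q!}{2^q}\,\frac{(h-1)!}{2^h}.
\]
Since $q!\le(h+1)\mu_q$, this is at most $2^{-p}\mu_q\mu_h\le2^{-p}\mu_p$.
\end{proof}

\subsection{The new tau-function}

Define $\tilde\tau$ by \eqref{miwa}, with $\tilde f_j$ in place of $f_j$. The next lemma is an instance of the standard action of vertex operators on the Sato Grassmannian \cite{MJD}. We prove it in order to fix the sign.

\begin{lem}\label{newtau}
One has $\displaystyle\tilde\tau=\tau-\Res_{\zeta=0}S(-\zeta)\,\cX(\zeta)\tau\,\frac{d\zeta}{2\zeta}$.
\end{lem}

\begin{proof}
Both sides are polynomials in the times, so it suffices to compare them at $t=-\sum_i[\zeta_i^{-1}]$. The determinant is affine in $S$, and $\tau$ depends only on odd times. Expanding by rows, we find
\[
\tilde\tau-\tau=-\sum_iS(\zeta_i)\prod_{j\ne i}\frac{\zeta_j+\zeta_i}{\zeta_j-\zeta_i}\ \tau\big(t+2[\zeta_i^{-1}]\big).
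\]
This is the sum of the residues at $w=\zeta_i$ of the rational form
\[
S(w)\prod_j\frac{\zeta_j+w}{\zeta_j-w}\ \tau\big(t+2[w^{-1}]\big)\frac{dw}{2w}.
\]
The form is regular at infinity, and its expansion at $w=0$ is $S(w)\cX(-w)\tau\,dw/2w$. The residue theorem and the substitution $w=-\zeta$ give the result.
\end{proof}

We also need the Schur expansion of $\tilde\tau$. For $\tau$ itself, the generating function used in the following proof goes back to \cite{Zho,BY}.

\begin{lem}\label{schur}
There are numbers $\alpha_{ij}$, $i,j\ge0$, which vanish unless $i+j+1=3p$ for an integer $p$, such that
\[
|\alpha_{ij}|\le2(p+1)(3/2)^p\mu_p\qquad(p\le m)
\]
and
\[
\tilde\tau=\sum_\kappa\pm\,\hbar^{|\kappa|/3}\det(\alpha_{i_\beta j_{\beta'}})_{\beta,\beta'=1}^\nu\ s_\kappa(t).
\]
The sum runs over partitions $\kappa$, with Frobenius coordinates $j_1>\dots>j_\nu$ and $i_1>\dots>i_\nu$.
\end{lem}

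\begin{proof}
Let $G(\zeta,\eta)=\tilde f_1(\zeta)\tilde f_0(-\eta)-\tilde f_0(\zeta)\tilde f_1(-\eta)$. Its constant term in $\hbar$ is $\zeta+\eta$. For $p\ge1$, the coefficient $G_p$ of $\hbar^p$ is a homogeneous Laurent polynomial of degree $1-3p$, with all exponents at most $1$. It vanishes for $\eta=-\zeta$, and also for $\eta=\zeta$ by \eqref{wronski}. Therefore
\[
\frac{G(\zeta,\eta)}{\zeta^2-\eta^2}=\frac1{\zeta-\eta}+\sum_{i,j\ge0}\alpha_{ij}\,\hbar^{(i+j+1)/3}\zeta^{-i-1}\eta^{-j-1}.
\]
Each $\alpha_{ij}$ is a partial sum of the coefficients of $G_p$. Lemma~\ref{airy} and \eqref{mu} give the stated bound.

Now expand in the region $|\eta|>|\zeta|$ and take the coefficient of $\eta^{-j-1}$. It follows that
\[
\zeta^j-\sum_i\alpha_{ij}\,\hbar^{(i+j+1)/3}\zeta^{-i-1}
\]
is a finite linear combination of the $\tilde f_k$. Comparing degrees in $\zeta$, we see that these elements arise from the $\tilde f_j$ by a unipotent triangular change of basis. This change does not affect \eqref{miwa}. The Cauchy--Binet expansion of \eqref{miwa} in the new basis is the asserted formula.
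\end{proof}

\section{Proof of the instanton formula}\label{sec4}

In this section we estimate
\[
\tilde Z(t)=e^{\cL}\prod_a\tilde\tau(t_a)
\]
and prove Theorem~\ref{main}. Constants denoted by $C$ may change from line to line. They never depend on $h$, $m$, or the order $p$ in $\hbar$.

\subsection{Products of weights}

\begin{lem}\label{parts}
Let $p=p_1+\dots+p_\nu\le m$, where $\nu\ge2$ and all $p_\beta\ge1$. Let $s$ be the sum of the $\lfloor\nu/2\rfloor$ smallest parts. Then
\[
\prod_\beta\mu_{p_\beta}\le\Big(\frac{2ep}{\nu s}\Big)^s\mu_p .
\]
\end{lem}

\begin{proof}
Each of these parts is at most $2p/\nu$, so the product of their weights is at most $(2p/\nu)^s$. The product of the other weights is at most $\mu_{p-s}\le\mu_p/\mu_s$. Since $s\le p/2$, we have $s\le h$, and so $\mu_s=s!\ge(s/e)^s$.
\end{proof}

\begin{lem}\label{func}
Let $Y=\sum_{p\ge1}Y_p\hbar^p$ satisfy $|Y_p|\le C_0\theta^p\mu_p$ for $p\le m$, and let $\theta'>\theta$. For $p\le m$, the coefficients of $\hbar^p$ in $e^Y$ and $\log(1+Y)$ are bounded by $C\theta'^{\,p}\mu_p$, where $C$ depends only on $C_0,\theta,\theta'$.
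\end{lem}

\begin{proof}
Both coefficients are bounded by $\theta^p\sum_\nu C_0^\nu\sum\prod_\beta\mu_{p_\beta}$, where the inner sum runs over compositions of $p$ into $\nu$ parts. Choose $\delta>0$ so small that
\[
\sum_{\nu\le\delta p}\binom p\nu C_0^\nu\le C(\theta'/\theta)^p .
\]
Together with \eqref{mu}, this controls the terms with $\nu\le\delta p$.

If $\nu>\delta p$ and $p$ is large, then $s\ge\delta p/3$ in Lemma~\ref{parts}. These terms contribute at most $\theta^p\mu_p(1+C_0)^p(6e/\delta^2p)^{\delta p/3}$, which is $O(\theta^p\mu_p)$.
\end{proof}

\subsection{The main estimate}

Write $\|t\|_r=\sup_{a,k}r^k|t_{a,k}|$.

\begin{prop}\label{bound}
Let $R$ be admissible, let $0<R_1<\frac23r^3<R$, and let $M>0$. For $\|t\|_r\le M$ and $p\le m$,
\[
\big|[\hbar^p]\log\tilde Z(t)\big|\le C\,\mu_p\,R_1^{-p}.
\]
\end{prop}

\begin{proof}
Choose $r_1<r$ with $R_1<\frac23r_1^3$. By Lemma~\ref{func}, it suffices to prove, for every $\varepsilon>0$, that
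\begin{equation}\label{Zbound}
\big|[\hbar^p]\tilde Z(t)\big|\le C_\varepsilon\,e^{3\varepsilon p}\,\mu_p\,\big(\tfrac23r_1^3\big)^{-p}.
\end{equation}
By Lemma~\ref{schur}, this coefficient is a sum over $N$-tuples of partitions $(\kappa^a)$ of total size $3p$. There are $e^{O(\sqrt p)}$ such tuples. Fix one of them, and let $\nu$ be the total number of its diagonal hooks.

We first bound the Gaussian convolution of $P(t)=\prod_as_{\kappa^a}(t_a)$. Since $R$ is admissible, the regular part of $B$ is holomorphic on each product $D_a(R)\times D_b(R)$. After enlarging $M$, Cauchy's inequalities give $|\varphi^{ab}_{kl}|\le M^2r^{-k-l}$. Let $P^\sharp$ be the polynomial obtained from $P$ by replacing each coefficient by its modulus. The operator $\cL$ is majorized by $\frac12(M\sum r^{-k}\partial/\partial t_{a,k})^2$. Thus
\[
|e^{\cL}P(t)|\le\mathbb E\,P^\sharp\big(t_{a,k}=M(1+|X|)r^{-k}\big),
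\]
where $X$ is a single standard real Gaussian variable.

Let $\mathsf h_k,\mathsf e_k$ be the complete and elementary symmetric functions, written in the times. Both are majorized by the coefficient of $w^k$ in $\exp\sum t_lw^l$. Evaluating this series at $w=r_1$, we obtain at the above point
\[
\mathsf h_k^\sharp,\ \mathsf e_k^\sharp\le r_1^{-k}e^{c(1+|X|)},\qquad c=\frac{Mr_1}{r-r_1}.
\]
The Schur function of a hook of size $q$ is a signed sum of at most $q$ products $\mathsf h_k\mathsf e_{q-k}$. By Giambelli's formula, $P$ is a signed sum of at most $\nu!$ products of $\nu$ hook functions, of total size $3p$. Moreover, $\mathbb E\,e^{2c\nu|X|}\le2e^{2c^2\nu^2}$. Since the product of the hook sizes is at most $C_\varepsilon^\nu e^{\varepsilon p/2}$, we conclude that
\[
|e^{\cL}P(t)|\le e^{C_\varepsilon\nu^2}e^{\varepsilon p/2}\,r_1^{-3p}.
\]

Next we expand the determinants in Lemma~\ref{schur}. The contribution of our tuple is at most
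\begin{equation}\label{term}
e^{C_1\nu^2}e^{\varepsilon p}\big(\tfrac23r_1^3\big)^{-p}\max\prod_{\beta=1}^\nu\mu_{p_\beta},
\end{equation}
where $C_1$ depends on $\varepsilon$. The maximum is over the nonzero monomials $\prod_\beta\alpha_{i_\beta j_{\beta'}}$ in the product of the determinants, and $3p_\beta=i_\beta+j_{\beta'}+1$. In particular, $\sum p_\beta=p$.

It remains to absorb the factor $e^{C_1\nu^2}$. If $C_1\nu^2\le\varepsilon p$, it is at most $e^{\varepsilon p}$, and $\prod\mu_{p_\beta}\le\mu_p$.

Suppose instead that $C_1\nu^2>\varepsilon p$. The indices $i_\beta$ belonging to one partition are distinct, so at most $3Nq$ of the numbers $p_\beta$ are $\le q$. The $k$-th smallest of them is therefore at least $k/3N$. For $\nu\ge2$, this gives $s\ge c_N\nu^2$ in Lemma~\ref{parts}, with $c_N>0$. Hence $2ep/\nu s\le C_2/\nu$, where $C_2=2eC_1/\varepsilon c_N$. For $\nu$ larger than a constant, we obtain
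\[
e^{C_1\nu^2}\prod_\beta\mu_{p_\beta}\le e^{C_1\nu^2}(C_2/\nu)^{c_N\nu^2}\mu_p\le\mu_p .
\]
For the remaining values of $\nu$, the factor $e^{C_1\nu^2}$ is bounded.

In every case, \eqref{term} is at most $C_\varepsilon e^{2\varepsilon p}\mu_p(\frac23r_1^3)^{-p}$. Summing over the tuples proves \eqref{Zbound}.
\end{proof}

If $z_i$ lies in a compact subset of $\Sigma\setminus D(R)$, then \eqref{xi} shows that the vector $(\xi_{a,k}(z_i))$ is bounded in the norm $\|\cdot\|_r$. By Cauchy's inequalities, Proposition~\ref{bound} therefore remains valid after applying $\cD_{z_1}\cdots\cD_{z_n}$.

\begin{cor}\label{Kbound}
Let $R$ be admissible and let $0<R_1<R$. Let $(z,\sigma z)$ range over a compact family of pairs in $\Sigma\setminus D(R)$ to which $K$ has been continued analytically. Let $z_1,\dots,z_n$ range over a compact subset of $\Sigma\setminus D(R)$, staying away from $z$ and $\sigma z$. Then
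\[
|K_k^{(n)}(z)|\le C\,k!\,R_1^{-k}.
\]
\end{cor}

\begin{proof}
The form $\int_\gamma B(\cdot,z')$ is holomorphic in $z'\in D(R)$. By \eqref{xi}, $\|T(z)\|_r$ is thus bounded whenever $\frac23r^3<R$. Apply Proposition~\ref{bound} with $h=m\ge k$, so that $\tilde Z=Z$ and $\mu_p=p!$. Lemma~\ref{func} then gives the required bound for the coefficients of $\exp(F(t+T(z))-F(t))$ and for their derivatives along the $\cD_{z_i}$. The series $K^{(n)}$ is a finite combination of these derivatives. Its coefficients are products of $K_0$ and the bounded quantities $\int_\gamma B(\cdot,z_i)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Take $h=\lfloor m/2\rfloor$. Terms quadratic in $S$ vanish modulo $\hbar^{m+1}$. Lemmas~\ref{newtau} and~\ref{vertex} therefore give
\[
\log\tilde Z(t)=F(t)-\sum_a\Res_{z=P_a}S(-\zeta)\,\mathbf K(z;t),\qquad
S(-\zeta)=\frac1{2\pi}\sum_{m/2<p\le m}\frac{\Gamma(p)\,\hbar^p}{A(z)^p}.
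\]
Take the coefficient of $\hbar^m$, apply $\cD_{z_1}\cdots\cD_{z_n}$, and set $t=0$. By Proposition~\ref{graph} and Lemma~\ref{vertex}, the right-hand side becomes $\omega_{g,n}$ minus the sum of residues in \eqref{formula}. By Proposition~\ref{bound}, the left-hand side is $O(\mu_mR_1^{-m})$ for every $R_1<R$. Finally,
\[
\mu_m=(h!)^2\le(m+1)\,2^{-m}\,m! .
\]
Choosing $R_1>R'/2$ completes the proof. \qed

\section{Large genus asymptotics}\label{sec5}

In this section we deform the contour in \eqref{formula}. We shall use the following estimate, valid for fixed $M$ and $1\le\theta<4$:
\begin{equation}\label{tail}
\sum_{M\le k<m/2}\Gamma(m-k)\,k!\,\theta^k=O\big(\Gamma(m-M)\big).
\end{equation}
To see this, note that the summands are logarithmically convex in $k$. The one with $k=M+1$ is $O(\Gamma(m-M-1))$. The last one is at most $m!(\sqrt\theta/2)^m$ times a power of $m$. Hence all summands with $k>M$ are $O(\Gamma(m-M-1))$, and there are fewer than $m$ of them.

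\subsection{Proof of Theorem~\ref{nodal}}

The only zero of $A$ in $U_a$ is the triple zero at $P_a$. Thus $\zeta=(3A/2)^{1/3}$ is holomorphic on $U_a$ and has a single simple zero. By Rouch\'e's theorem, it takes each value with $\frac23|\zeta|^3<\rho$ exactly once. It follows that $\rho$ is admissible and that $D_a(\rho)$ lies in the interior of $U_a$.

Apply Theorem~\ref{main} with $R=\rho$ and $R'=3\rho/2$. The error is exponentially smaller than $\Gamma(m)\rho^{-m}$. The forms $A^{k-m}K^{(n)}_k$ are holomorphic on $U_a\setminus\{P_a\}$, so the residues are integrals over $\partial U_a$. There $|A|\ge\rho$, and $|K_k^{(n)}|\le Ck!(2/\rho)^k$ by Corollary~\ref{Kbound}. Using \eqref{tail}, we obtain
\[
\omega_{g,n}=\frac1{2\pi}\sum_a\sum_{k\le M}\frac{\Gamma(m-k)}{2\pi\mathrm i}\oint_{\partial U_a}\frac{A^kK_k^{(n)}}{A^m}+O\big(\Gamma(m-M-1)\rho^{-m}\big).
\]

Each of these finitely many integrals has a complete expansion by Laplace's method, with contributions from the points of $\mathcal N$. Near $z_*\in\mathcal N$, put $w=w(z_*)+\mathrm i\,dw(v_*)\,x$. Then $A=A(z_*)(1+x^2/2+O(x^3))$. Since the minimum of $|A|$ is nondegenerate, the oriented boundary makes an angle less than $\pi/4$ with the positive $x$-direction. The leading contribution of $z_*$ is therefore
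\[
\frac{\Gamma(m)}{(2\pi)^2}\,A(z_*)^{-m}K_0^{(n)}(v_*)\sqrt{\frac{2\pi}m}.
\]
As $K^{(n)}_0=K_0\prod_i\int_\gamma B(\cdot,z_i)$, this is the stated value of $c_0$. \qed

\subsection{Proof of Theorem~\ref{open}}

Let $m=2g-1$, and let $z_1\in D_a(R)\setminus\{P_a\}$ have coordinate $\zeta_1$. Put $\rho=|A(z_1)|$, and choose
\[
\rho/2<R_1<R_2<\rho<R_3<R\qquad\text{with}\qquad R_1R_3>\rho^2 .
\]
These inequalities persist when $z_1$ varies slightly. We apply Theorem~\ref{main} with the admissible radius $R_2$. Its error is exponentially smaller than $m!\rho^{-m}$.

Move all contours to the circles $|A|=R_3$. By Corollary~\ref{Kbound}, the integrals over these circles are bounded by
\[
C\sum_{k<m/2}\Gamma(m-k)\,k!\,R_3^{k-m}R_1^{-k}\le C\,m!\,(R_1R_3)^{-m/2}.
\]
This is again exponentially smaller than $m!\rho^{-m}$.

During the deformation we cross the poles of $K^{(1)}=K\Lambda_{\{1\}}$ at $z=z_1$ and $z=\sigma z_1$. They come only from the term $\int_\gamma B(\cdot,z_1)$, whose singular part is
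\[
\Big(\frac1{\zeta-\zeta_1}+\frac1{\zeta+\zeta_1}\Big)d\zeta_1 .
\]
We have $\sigma^*K_k=(-1)^kK_k$ and $\sigma^*A=-A$, and $m$ is odd. The two residues are therefore equal. Up to exponentially smaller terms,
\[
\omega_{g,1}(z_1)=-\frac1\pi\sum_{k<m/2}\Gamma(m-k)A(z_1)^{k-m}K_k(z_1).
\]
Since $|K_k(z_1)|\le Ck!R_1^{-k}$ and $\rho/R_1<2$, the theorem follows from \eqref{tail}. \qed

\subsection{Proof of Theorem~\ref{hyper}}

The metric $|dA|=|2y\,dx|$ is complete on the affine curve, and its cone points are the $P_a$. No geodesic of length less than $L$ starting at $P_a$ reaches a cone point. Hence $\zeta_a^{-1}$ extends to a local isometry $\iota_a$ of the disc $\{|A|<L\}$, and only the center is mapped to a cone point. Lifting paths through $\iota_a$ gives two facts:
\begin{enumerate}
\item the radius $L/2$ is admissible;
\item for $0<\delta\le\frac12$, the image of the circle $|A|=(1-\delta)L$ lies outside $D(\delta L)$.
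\end{enumerate}

In terms of the prime form $E$, we have $K_0=d\zeta/E(\zeta,-\zeta)$. Since $z\ne\sigma z$ away from the cone points, all $K_k$ continue holomorphically to the punctured disc $0<|A|<L$.

Apply Theorem~\ref{main} with $R=L/2$. The error is $O(m!R'^{-m})$ for every $R'<L$, so it remains to bound the residues. Fix $\varepsilon>0$ such that $1/2\varepsilon$ is an integer. For $k<m/2$, put $\theta=k/m$ and choose $\delta\in\{\varepsilon,2\varepsilon,\dots,\frac12\}$ with $\theta\le\delta\le\theta+\varepsilon$. We compute the $k$-th residue on the circle $|A|=(1-\delta)L$. By Corollary~\ref{Kbound}, it is at most
\[
C\,e^{\varepsilon m}L^{-m}\frac{(m-k)!\,k!}{(1-\delta)^{m-k}\delta^k}.
\]
The constant is uniform because $\delta$ takes finitely many values. Since
\[
(m-k)!\,k!\le(m+1)!\,\theta^k(1-\theta)^{m-k},
\]
the residue is at most $C(m+1)!\,e^{\varepsilon m}(1+2\varepsilon)^mL^{-m}$. Summing over $k$ and letting $\varepsilon\to0$ proves the theorem. \qed

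\section{Hurwitz spaces and Weil--Petersson volumes}\label{sec6}

In this section we verify the nodal condition in the two applications.

\subsection{Proof of Corollary~\ref{hurwitz}}

Near the distinguished critical point,
\[
A=\tfrac23y_1w^3+\tfrac25y_3w^5+O(w^7).
\]
For small $y_1\ne0$, the form $dA$ has two simple zeros $\pm w_*$ near the origin, with $w_*^2\sim-y_1/y_3$. Thus $A_*=A(w_*)\sim\frac4{15}y_1w_*^3$, which gives the formula for $A_*^2$. As $u\to u^0$,
\[
\frac{A(w_*v)}{A_*}\longrightarrow\frac{5v^3-3v^5}2
\]
locally uniformly in $v$. The limit has no zeros in $0<|v|\le1$. On the unit circle its modulus is $|5-3v^2|/2$, which has nondegenerate minima exactly at $v=\pm1$.

For $u$ near $u^0$, the points $v=\pm1$ are critical points of $A(w_*v)$. They therefore remain the only minima of its modulus on the circle, and they are nondegenerate. Take $U_a=\{|w|\le|w_*|\}$. At every other critical point take a small disc of fixed radius; on its boundary $|A|>|A_*|$ for $u$ near $u^0$. The curve is then nodal, with $\mathcal N=\{\pm w_*\}$.

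Since $m=2g-2$ is even, the two nodes contribute equally. Theorem~\ref{nodal} gives the asserted expansion with $c(u)=2(2\pi)^{-3/2}K_0(v_*)$, because $\Gamma(m)/\sqrt m=\Gamma(m-\frac12)(1+O(m^{-1}))$. The limit polynomial has second derivative $-15$ at $v=1$, so $dw(v_*)\sim w_*/\sqrt{15}$. As $K_0=(1+O(w^2))\,dw/2w$, we find $c(u)\to(2\pi)^{-3/2}/\sqrt{15}$. \qed

\subsection{Proof of Corollary~\ref{WP}}

Consider the spectral curve
\[
\Sigma=\mathbb C,\qquad x=\frac{z^2}2,\qquad y=\frac{\sin2\pi z}{2\pi},\qquad B=\frac{dz\,dz'}{(z-z')^2}.
\]
By \cite{Mir,EOWP}, in our conventions $F_g=V_{g,0}$ and
\[
\omega_{g,1}=-\sum_dI_d\,\frac{(2d+1)!!\,dz}{z^{2d+2}},\qquad V_{g,1}(b)=\sum_dI_d\,\frac{b^{2d}}{2^dd!},\qquad I_d=\int_{\overline{\mathcal M}_{g,1}}e^{2\pi^2\kappa_1}\psi_1^d .
\]
The action is the function $A$ in the statement of the corollary. The product formula for the Bessel function $J_{3/2}$ gives
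\begin{equation}\label{prod}
A(z)=\frac23z^3\prod_{j\ge1}\Big(1-\frac{z^2}{r_j^2}\Big),
\end{equation}
where the $r_j$ are real and greater than $\frac12$. On the circle $|z|=\frac12$, the modulus of $A$ is thus smallest exactly at $z=\pm\frac12$, and these minima are nondegenerate. Moreover,
\[
A(\tfrac12)=\frac1{4\pi^2},\qquad A'(\tfrac12)=0,\qquad A''(\tfrac12)=-1 .
\]
The curve is therefore nodal. We have $K_0=dz/2z$, so $K_0(v_*)=1/2\pi$ at both nodes. Theorem~\ref{nodal} yields
\[
V_{g,0}\sim\frac2{(2\pi)^{5/2}}\,\frac{(2g-3)!\,(4\pi^2)^{2g-2}}{\sqrt{2g}}=\frac{(2g-3)!\,(4\pi^2)^{2g-3}}{\sqrt{\pi g}} .
\]
By \cite[Theorem 1.2]{MZ}, there is a constant $C$, independent of $n$, such that
\[
V_{g,n}=C\,(2g-3+n)!\,(4\pi^2)^{2g-3+n}g^{-1/2}\big(1+O(g^{-1})\big)
\]
for every fixed $n\ge0$. The case $n=0$ shows that $C=1/\sqrt\pi$, which proves \eqref{zograf}.

For \eqref{long}, we start from
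\[
V_{g,1}(b)=-\frac1b\Res_{z=0}e^{bz}\omega_{g,1}(z).
\]
By \eqref{prod}, $(\log A)'$ decreases from $+\infty$ to $0$ on $(0,\frac12)$, so $z_0$ is well defined. We integrate over the circle $|\zeta|=\zeta(z_0)$, which lies in $D(1/4\pi^2)$. On this circle $|A|$ is constant, and Theorem~\ref{open} gives uniformly
\[
\omega_{g,1}=-\frac{\Gamma(m)}{\pi A^m}\frac{dz}{2z}\big(1+O(m^{-1})\big).
\]
By \eqref{prod}, $z=\zeta\prod_j(1-z^2/r_j^2)^{-1/3}$. Lagrange inversion shows that $z(\zeta)=\zeta+\cdots$ has nonnegative Taylor coefficients. Hence $\operatorname{Re}z$ attains its maximum on the circle only at $z_0$, and this maximum is nondegenerate. The point $z_0$ is a saddle point of $\ell z-\log A$. Laplace's method now gives \eqref{long}. \qed

\begin{thebibliography}{99}

\bibitem{Dub} B. Dubrovin, Geometry of 2D topological field theories, in \emph{Integrable Systems and Quantum Groups}, Lecture Notes in Math. 1620, Springer, 1996.

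\bibitem{Alm} G. F. de Almeida, Open Hurwitz flat F manifolds, arXiv:2503.09258.

\bibitem{Ma} S. Ma, Generalized Frobenius structures on Hurwitz spaces, their open extensions and associated principal hierarchies, arXiv:2610.39411.

\bibitem{EO} B. Eynard and N. Orantin, Invariants of algebraic curves and topological expansion, \emph{Commun. Number Theory Phys.} 1 (2007).

\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin and L. Spitz, Identification of the Givental formula with the spectral curve topological recursion procedure, \emph{Comm. Math. Phys.} 328 (2014).

\bibitem{DNOPS} P. Dunin-Barkowski, P. Norbury, N. Orantin, A. Popolitov and S. Shadrin, Primary invariants of Hurwitz Frobenius manifolds, \emph{Proc. Sympos. Pure Math.} 100 (2018).

\bibitem{She} S. Shenker, The strength of nonperturbative effects in string theory, in \emph{Random Surfaces and Quantum Gravity} (Carg\`ese, 1990), Plenum, 1991.

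\bibitem{Dav} F. David, Phases of the large-$N$ matrix model and non-perturbative effects in 2D gravity, \emph{Nuclear Phys. B} 348 (1991).

\bibitem{DMP} N. Drukker, M. Mari\~no and P. Putrov, Nonperturbative aspects of ABJM theory, \emph{J. High Energy Phys.} 11 (2011), 141.

\bibitem{MSW} M. Mari\~no, R. Schiappa and M. Weiss, Nonperturbative effects and the large-order behavior of matrix models and topological strings, \emph{Commun. Number Theory Phys.} 2 (2008).

\bibitem{SSS} P. Saad, S. Shenker and D. Stanford, JT gravity as a matrix integral, arXiv:1903.11115.

\bibitem{EGGLS} B. Eynard, E. Garcia-Failde, P. Gregori, D. Lewa\'nski and R. Schiappa, Resurgent asymptotics of Jackiw--Teitelboim gravity and the nonperturbative topological recursion, arXiv:2305.16940.

\bibitem{Agg} A. Aggarwal, Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials, \emph{Invent. Math.} 226 (2021).

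\bibitem{GYZ} J. Guo, D. Yang and D. Zagier, On uniform large genus asymptotics of Witten's intersection numbers, arXiv:2603.15233.

\bibitem{EGGGL} B. Eynard, E. Garcia-Failde, A. Giacchetto, P. Gregori and D. Lewa\'nski, Resurgent large genus asymptotics of intersection numbers, arXiv:2309.03143.

\bibitem{Kap} A. Kapaev, Quasi-linear Stokes phenomenon for the Painlev\'e first equation, \emph{J. Phys. A} 37 (2004).

\bibitem{MZ} M. Mirzakhani and P. Zograf, Towards large genus asymptotics of intersection numbers on moduli spaces of curves, \emph{Geom. Funct. Anal.} 25 (2015).

\bibitem{Zog} P. Zograf, On the large genus asymptotics of Weil--Petersson volumes, arXiv:0812.0544.

\bibitem{BEG} G. Borot, B. Eynard and A. Giacchetto, The factorial growth of topological recursion, arXiv:2409.17838.

\bibitem{Shr} V. Shramchenko, Deformations of Hurwitz Frobenius structures, \emph{Int. Math. Res. Not.} (2005).

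\bibitem{Eyn} B. Eynard, Invariants of spectral curves and intersection theory of moduli spaces of complex curves, \emph{Commun. Number Theory Phys.} 8 (2014).

\bibitem{Kon} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, \emph{Comm. Math. Phys.} 147 (1992).

\bibitem{KS} V. Kac and A. Schwarz, Geometric interpretation of the partition function of 2D gravity, \emph{Phys. Lett. B} 257 (1991).

\bibitem{DLMF} F. Olver, D. Lozier, R. Boisvert and C. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{MJD} T. Miwa, M. Jimbo and E. Date, \emph{Solitons}, Cambridge University Press, 2000.

\bibitem{Zho} J. Zhou, Explicit formula for Witten--Kontsevich tau-function, arXiv:1306.5429.

\bibitem{BY} F. Balogh and D. Yang, Geometric interpretation of Zhou's explicit formula for the Witten--Kontsevich tau function, \emph{Lett. Math. Phys.} 107 (2017).

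\bibitem{Mir} M. Mirzakhani, Weil--Petersson volumes and intersection theory on the moduli space of curves, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{EOWP} B. Eynard and N. Orantin, Weil--Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models, arXiv:0705.3600.

\end{thebibliography}

\end{document}
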